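\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\qed}{\null \hfill \rule{2mm}{2mm}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\br}{\mathbf{r}}

\begin{document}

\title{{\Large{\bf Close conjugates and the gap between \\ Mahler's and Koksma's exponents}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\tau<3/4$, we show that Mahler's and Koksma's exponents of a real number
can be prescribed in all degrees $n$ at once, with any differences up to $\tau n$ for
large $n$, provided that they exceed a constant multiple of $n$.
In particular, the two types of an $S$-number can differ by any amount less than $3/4$.
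\end{abstract}

\section{Introduction}

We write $H(P)$ for the largest modulus of a coefficient of a polynomial $P$.
For an algebraic number $\alpha$ with minimal polynomial $P$ over $\Z$, we put $H(\alpha)=H(P)$.
Let $\xi$ be a transcendental real number and $n\ge 1$ an integer.
Mahler's exponent $w_n(\xi)$ and Koksma's exponent $w_n^*(\xi)$ are the suprema of
the real numbers $w$ for which
$$
|P(\xi)|\le H(P)^{-w}, \quad\mbox{respectively}\quad |\xi-\alpha|\le H(\alpha)^{-w-1},
$$
has infinitely many solutions in integer polynomials $P$, respectively algebraic numbers $\alpha$,
of degree at most $n$. The corresponding types of $\xi$ are
$$
w(\xi)=\limsup_{n\to\infty}\frac{w_n(\xi)}{n}
\quad\mbox{and}\quad
w^*(\xi)=\limsup_{n\to\infty}\frac{w_n^*(\xi)}{n},
$$
and $\xi$ is an $S$-number when $w(\xi)$ is finite. Wirsing \cite{Wir} proved that
\begin{equation}\label{wir}
w_n^*(\xi)\le w_n(\xi)\le w_n^*(\xi)+n-1 .
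\end{equation}
The Main Problem of Bugeaud's monograph \cite[Chapter 3]{BuLiv} asks whether any two
non-decreasing sequences satisfying (\ref{wir}) and $w_n^*\ge n$ are the sequences of
exponents of some real number.

This question is tied to root separation. The two exponents can differ only because of
irreducible polynomials with an unusually small derivative at a root, that is,
with close roots. Let $e(n)$ be the supremum of the numbers $e$ such that infinitely many
separable integer polynomials $P$ of degree $n$ have two roots within $H(P)^{-e}$
of each other, and define $e_{\rm irr}(n)$ in the same way with irreducible polynomials.
Mahler \cite{Mah} showed that $e(n)\le n-1$. For $n\ge 4$, Bugeaud and Dujella \cite{BD1,BD2} obtained
$$
e_{\rm irr}(n)\ge \frac n2+\frac{n-2}{4(n-1)}
\quad\mbox{and}\quad
e(n)\ge\frac{2n-1}{3}.
$$
See \cite{Bu26} for recent improvements when $n=4,5$, due to Badziahin and Pejkovi\'c,
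and \cite{BBG} for the distribution of close conjugates with exponent at most $(n+1)/3$.

Refining Schmidt's construction of $T$-numbers \cite{Sch}, R.~C.~Baker \cite{Bak} solved
the Main Problem for sequences such that $w_n$ exceeds a certain cubic polynomial in $n$ and
$$
w_n-w_n^*\le \frac{n-1}{n};
$$
see \cite[Chapter 7]{BuLiv}. Larger differences have been obtained for one degree at a time.
Bugeaud \cite{Bu1} showed that $w_n-w_n^*$ takes every value in $[0,n/4]$, and this
interval was extended in \cite{BD1} to
$$
\Bigl[0,\ \frac n2+\frac{n-2}{4(n-1)}\Bigr).
$$
The possible pairs $(w_2,w_2^*)$ have recently been determined in \cite{SKTO}.
Bugeaud and Dujella remark in \cite{BD2} that their bound of order $2n/3$ does not appear to
be of use for this question.

Here we go beyond the order $n/2$. We do so in all degrees simultaneously,
and for sequences which may grow as slowly as a multiple of $n$.

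\begin{theorem}\label{tm1}
For every real number $\tau$ with $0<\tau<3/4$, there is a constant $C=C(\tau)$ with the following
property. Let $(w_n)_{n\ge1}$ and $(w_n^*)_{n\ge1}$ be non-decreasing sequences of
real numbers such that $w_n=w_n^*$ for $n<C$ and
$$
Cn\le w_n^*\le w_n\le w_n^*+\tau n, \quad\mbox{for $n\ge 1$}.
$$
Then there is a transcendental real number $\xi$ such that
$$
w_n(\xi)=w_n \quad\mbox{and}\quad w_n^*(\xi)=w_n^*, \quad\mbox{for every $n\ge1$}.
$$
\end{theorem}

By (\ref{wir}), the two types of an $S$-number differ by at most $1$. We have found no
example in the literature for which they differ at all.

\begin{theorem}\label{tm2}
Let $0\le\delta<3/4$. For every sufficiently large real number $\sigma$, there is
an $S$-number $\xi$ with
$$
w^*(\xi)=\sigma \quad\mbox{and}\quad w(\xi)=\sigma+\delta .
$$
\end{theorem}

As in \cite{Sch,Bak,Bu1}, the number $\xi$ is a limit of algebraic numbers $\alpha$.
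Our construction yields $e_{\rm irr}(n)\ge(3/4-o(1))n$ along the way, but close conjugates
alone are far from sufficient for Theorem \ref{tm1}. For $w_m(\xi)$ to be of order $m$,
the numbers $\alpha$ of every degree $n$ must be badly approximable in degree $m$,
with an exponent $O(m)$ which does not depend on $n$.
Liouville's inequality only gives an exponent of order $n$, and the theorems of Roth and Schmidt
say nothing about heights bounded by a power of $H(\alpha)$.
Our last result supplies the required measure. In its statement and in Sections 5 and 6,
an irreducible integer polynomial is understood to be non-constant and primitive.

\begin{theorem}\label{tm3}
For $0<\tau<3/4$, there is a constant $c=c(\tau)\ge1$ with the following property.
Let $n,m_0,M$ be positive integers, $\varepsilon>0$, and $0\le\delta\le\tau n$, with $\delta=0$ if $n<c$.
Let $\cG\subset(0,1)$ be a set of positive Lebesgue measure.
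Then, for arbitrarily large $Y$, there is a real algebraic number $\alpha$ of degree $n$,
with minimal polynomial $P$ and height $H\ge Y^M$, such that

{\rm (a)} $H^{1-\delta-\varepsilon}\le|P'(\alpha)|\le H^{1-\delta+\varepsilon}$;

{\rm (b)} $|R(\alpha)|\ge H(R)^{-cm}$ for every irreducible integer polynomial $R\ne\pm P$
of degree $m\le m_0$ with $Y\le H(R)\le H^M$;

{\rm (c)} $|\alpha-\theta|\le Y^{-M}$ for some $\theta$ in $\cG$.
\end{theorem}

The polynomials $P$ are specializations at $t=1/T$ of polynomials in $x$ and $t$
which define curves with a very degenerate double point.
We obtain this point in Section 2 from a conic tangent to three lines, pulled back by a power map.
Such pull-backs are a classical source of curves with many singular points
(see Hirano \cite{Hir} and the survey \cite{GS}); here almost all of the contribution
has to be gathered at one point. In Section 3 we achieve this by means of a tower of polynomials,
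modelled on the approximate roots of Abhyankar and Moh \cite{AM}, with free coefficients at every level.
In Section 4 we differentiate with respect to these coefficients, as Ein and Lazarsfeld \cite{EL}
and Xu \cite{Xu} did for moving singular curves, and get a zero estimate of the optimal order.
Section 5 turns it into (b) by Siegel's lemma and Gelfond's resultant argument.

Theorem \ref{tm1} does not settle the whole Main Problem. It leaves out the range $n\le w_n^*<Cn$,
nonzero differences in small degrees, and differences between $3n/4$ and $n-1$. We do not prove that $3/4$ is optimal.
It is, however, the constant in the known upper bound for the analogous geometric question:
an $A_k$-singularity of a plane curve of degree $d$ has $k\le(3/4+o(1))d^2$; see \cite{GN}.

In what follows, $\ord$ denotes the order of a power series in $t$, and subscripts such as
$F_W$ or $Q_y$ denote partial derivatives. When a power series $\gamma(t)$ is substituted for $x$ or $y$
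in a polynomial $G$, we write $G(\gamma)$ for $G(\gamma(t),t)$.

\section{A curve with a deep cusp}

Let $N\ge7$ be an integer congruent to $1$ modulo $6$, and put $\mu=(2N+1)/3$.
Let $A,B,W$ be indeterminates of weights $1,1,3$, and let $\lambda_1,\lambda_2,\lambda_3$ be the roots of
$$
\lambda(\lambda-A)(\lambda+B)=W.
$$
We set $u_i=(\lambda_i-A)\lambda_i^N$ and
$$
F(A,B,W)=2(u_1^2+u_2^2+u_3^2)-(u_1+u_2+u_3)^2=(u_1-u_2-u_3)^2-4u_2u_3 .
$$
Being symmetric in the $\lambda_i$, this is a polynomial in $\Z[A,B,W]$. It is homogeneous
of weight $2N+2=3\mu+1$.

\begin{lemma}\label{lemF}
{\rm (a)} The polynomial $F$ has degree $\mu$ in $W$, with leading coefficient $(4N-8)A-(4N+4)B$.

{\rm (b)} There is a series $f(b)=b^{2N}+\cdots$ in $\Q[[b]]$ such that $F(1,b^2,f(b))=0$ and
$F_W(1,b^2,f(b))$ has order exactly $N^2$ in $b$.

{\rm (c)} The polynomial $F$ is absolutely irreducible.
\end{lemma}

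\pf
Let $p_k=\lambda_1^k+\lambda_2^k+\lambda_3^k$. Modulo the ideal $(A,B)^2$, we have
$p_k\equiv(A-B)p_{k-1}+Wp_{k-3}$, whence
$$
p_{3i}\equiv3W^i,\quad p_{3i+1}\equiv(3i+1)(A-B)W^i,\quad p_{3i+2}\equiv0 .
$$
Therefore $\sum u_i=p_{N+1}-Ap_N\equiv0$ and
$$
\sum u_i^2\equiv p_{2N+2}-2Ap_{2N+1}\equiv\bigl((2N+2)(A-B)-6A\bigr)W^\mu .
$$
By homogeneity, this gives (a).

For (b), put $A=1$, $B=b^2$ and $W=b^{2N}z$. We apply Hensel's lemma near $\lambda=1$, and,
after the substitution $\lambda=b^2\lambda'$, near $\lambda'=-1$ and $\lambda'=0$.
It shows that the three roots lie in $\Q[z][[b^2]]$ and that, up to factors $1+O(b^2)$,
$$
\lambda_1-1\sim b^{2N}z,\quad \lambda_2\sim-b^2,\quad \lambda_3\sim-b^{2N-2}z .
$$
Since $N$ is odd, we get
$$
u_1\sim b^{2N}z,\quad u_2\sim b^{2N},\quad u_3\sim b^{2N(N-1)}z^N .
$$
Thus $u_1-u_2-u_3=b^{2N}\varphi$ and $u_2u_3=b^{2N^2}\psi^2$, where $\varphi,\psi$ belong to
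$\Q[[z-1,b^2]]$, $\psi$ is a unit, and $\varphi\equiv z-1$ modulo $b^2$. Consequently,
\begin{equation}\label{fact}
F(1,b^2,b^{2N}z)=b^{4N}\bigl(\varphi-2b^{N^2-2N}\psi\bigr)\bigl(\varphi+2b^{N^2-2N}\psi\bigr).
\end{equation}
The first factor in brackets has a zero $z(b)=1+O(b^2)$, at which its derivative in $z$ is a unit and
the second factor has order $N^2-2N$. Hence $f(b)=b^{2N}z(b)$ satisfies (b).
As $N^2-2N$ is odd, the second factor vanishes at $z(-b)$, and so $f(-b)\ne f(b)$.

For (c), write $F=F_1F_2$ over $\overline{\Q}$, where $F_1$ is irreducible and vanishes at $(1,b^2,f(b))$.
Both factors are homogeneous. The polynomial $F_1(1,b^2,W)$ is divisible by $(W-f(b))(W-f(-b))$,
so $F_1(1,b^2,0)$ is divisible by $b^{4N}$. It is not zero, because
$$
F(A,B,0)=(A+B)^2B^{2N}.
$$
Thus $F_1$ has weight at least $2N$, and $F_2$ has weight at most $2$ and does not involve $W$.
It then divides both $(A+B)^2B^{2N}$ and the leading coefficient found in (a), so it is constant.
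\qed

\section{Parametric families with close roots}

Let $\tau$ be fixed. We choose an integer $N_0\ge15$ such that
\begin{equation}\label{N0}
3N^2>\tau(2N+7)(2N+15), \quad\mbox{for $N\ge N_0-7$}.
\end{equation}
For large $n$, let $a=2^k$ be defined by $2N_0a\le n<4N_0a$, and let $N$ be the largest integer
congruent to $1$ modulo $6$ with $(2N+3)a\le n$. Then
$$
n<(2N+15)a \quad\mbox{and}\quad N_0-7\le N<2N_0 .
$$
We fix $n_0=n_0(\tau)$ such that $a>(2N+2)\mu$ whenever $n\ge n_0$, where $\mu$ is as in Section 2.

Let $n\ge1$ and $L\ge3$ be integers, and let $0\le\delta\le\tau n$, with $\delta=0$ if $n<n_0$.
We say that a polynomial in $y,t$ has {\it corner} $(p,q)$ if it has degree $p$ in $y$ and degree $q$ in $t$,
and contains the monomial $y^pt^q$. We are going to construct a polynomial
$Q\in\Z[\bv,y,t]$, where $\bv$ is a tuple of indeterminates, with the following properties:

\smallskip
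(Q1) $Q$ is irreducible in $\Q[\bv,y,t]$ and has a corner $(n,J)$;

(Q2) $Q$ has a root $y=\omega$ in $t^L\,\Q[\bv][[t]]$;

(Q3) the integers $u=\ord Q_y(\omega)$ and $h=J+nL$ satisfy $|u/h-\delta|<2/L$.
\smallskip

If $n<n_0$, we simply take $Q=y-t^L(1+y^n)$, with no parameter $\bv$. It is irreducible
by Eisenstein's criterion at $y$, and we have $u=0$ and $h=(n+1)L$.

In the rest of this section we assume that $n\ge n_0$. We write
$$
n=\mu n_W+n_A, \quad\mbox{with } a<n_A\le a+\mu .
$$
Since $(3\mu+1)n_A\le(2N+2)(a+\mu)<n$, we have $n_W>3n_A$.
Put $g=N_0L$, and let $\ell\ge3ag+4$ be an integer, to be chosen at the end. For $0\le i\le k$, set
$$
V_i=1+t\sum_{p,q}v_{i,p,q}\,y^pt^q ,
$$
where the sum is over $0\le p\le2^i$, $0\le q<2^ig$ if $i<k$, and over
$0\le p\le n_W-a$, $0\le q<\ell-ag$ if $i=k$. We define
\begin{equation}\label{tower}
E_0=y-t^g,\qquad E_{i+1}=D_i-E_iV_i\quad(0\le i\le k),
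\end{equation}
where
$$
D_0=y^2t^{2g},\qquad D_i=E_{i-1}^4\quad(1\le i<k),\qquad D_k=E_{k-1}^6 .
$$
Finally, we put
$$
A=1+v't+v''y+y^{n_A}t^{ag+1},\quad B=E_k,\quad W=E_{k+1},\quad Q=F(A,B,W).
$$
The tuple $\bv$ consists of $v'$, $v''$ and all the $v_{i,p,q}$.

\medskip
\noindent{\it Proof of} (Q1).
By induction, $E_i$ has corner $(2^i,2^ig)$ for $1\le i\le k$, and $W$ has corner $(n_W,\ell)$.
No cancellation occurs, since the coefficients of $V_i$ do not appear in $D_i$.
In each of the variables $y,t$ we have $\deg B<\deg A<\frac13\deg W$.
By Lemma \ref{lemF}(a), the term $AW^\mu$ of $F$ dominates, and $Q$ has corner $(n,J)$ with
$$
J=\mu\ell+ag+1 .
$$

Let $\mathcal R$ be the polynomial ring over $\Q$ in $y$, $t$ and all the parameters except
$v'$, $v''$, $v_{k-1,0,0}$, $v_{k,0,0}$. It contains $E_{k-1}$, $D_{k-1}$ and $D_k$.
Over the field of fractions of $\mathcal R$, an affine change of variables replaces these four
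parameters by $A$, $v''$, $B$, $V_k$, and
$$
Q=F(A,B,D_k-BV_k).
$$
By Lemma \ref{lemF}(c), this polynomial is irreducible once $B$ is inverted, and by Lemma \ref{lemF}(a)
it is not divisible by $B$. It remains to show that no prime element $\pi$ of $\mathcal R$ divides $Q$.

Suppose that $\pi$ does. It does not divide both $y$ and $t$, so, modulo $\pi$, the element $A$ is
transcendental over the field generated by the residues $B_0,W_0$ of $B,W$.
Hence $F(X,B_0,W_0)$ vanishes identically in $X$. By homogeneity, $F$ is then divisible by
$B_0^3W-W_0B^3$ if $B_0\ne0$, and by $B$ if $B_0=0\ne W_0$. Both cases contradict Lemma \ref{lemF}(c).
Thus $\pi$ divides $E_k$ and $E_{k+1}$. Going down (\ref{tower}), we find that it divides
$E_0$ and $D_0$, which is absurd.

\medskip
\noindent{\it Proof of} (Q2).
We have $E_i\equiv(-1)^iy$ modulo $(t,y^2)$. So $E_i$ has a unique root $\beta_i$ of positive order,
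and $\ord E_i(\gamma)=\ord(\gamma-\beta_i)$ for every power series $\gamma$ of positive order.
We claim that, for such $\gamma$ and $0\le i\le k$,
\begin{equation}\label{contact}
\ord E_i(\gamma)>4^ig\quad\Longrightarrow\quad E_l(\gamma)=t^{4^{l+1}g}(1+O(t))\ \mbox{ for }0\le l<i .
\end{equation}
For $i=0$ there is nothing to prove. Assume that (\ref{contact}) holds for some $i<k$. Then
$\ord E_i(\gamma)>4^ig$ implies $D_i(\gamma)=t^{4^{i+1}g}(1+O(t))$; for $i=0$, this is because
$\gamma=t^g(1+O(t))$. Taking $\gamma=\beta_i$, we obtain
$$
\ord(\beta_i-\beta_{i+1})=\ord E_{i+1}(\beta_i)=4^{i+1}g .
$$
If now $\ord E_{i+1}(\gamma)>4^{i+1}g$, it follows that $\ord E_i(\gamma)=4^{i+1}g>4^ig$, and
the relation $E_iV_i=D_i-E_{i+1}$ gives (\ref{contact}) for $i+1$.

Put $s=4^kg=a^2g$ and $b=t^{3s}\zeta$, where $\zeta$ is an unknown. By Hensel's lemma, the equation
$B=Ab^2$ has a solution $y=\gamma$ in $t\,\Q[\bv,\zeta][[t]]$. By (\ref{contact}), we have
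$D_k(\gamma)=t^{6s}(1+O(t))$, so that
$$
W(\gamma)-A(\gamma)^3f(b)=t^{6s}\bigl(1-\zeta^2+O(t)\bigr).
$$
A second application of Hensel's lemma gives $\zeta$ in $1+t\,\Q[\bv][[t]]$ for which this vanishes.
Let $\omega$ be the resulting value of $\gamma$. Since
\begin{equation}\label{dehom}
Q=A^{2N+2}F(1,B/A,W/A^3),
\end{equation}
we have $Q(\omega)=0$. Moreover,
\begin{equation}\label{orders}
\ord E_i(\omega)=4^{i+1}g\quad(i<k),\qquad \ord E_k(\omega)=6s,\qquad \ord E_{k+1}(\omega)=6Ns .
\end{equation}
In particular, $\ord\omega=g\ge L$.

\medskip
\noindent{\it Proof of} (Q3).
At the point $(1,b^2,f(b))$ we have $2bF_B=-f'(b)F_W$, so $F_B$ has larger order than $F_W$.
The derivative of $W/A^3$ with respect to $y$ is a unit at $\omega$. Hence (\ref{dehom})
and Lemma \ref{lemF}(b) give
$$
u=3sN^2=3N^2a^2g .
$$
For $\ell=3ag+4$, we have $J\le(2N+3)ag$ and $nL<4ag$. Then, by (\ref{N0}),
$$
\frac uh>\frac{3N^2a}{2N+7}>\tau n\ge\delta .
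$$
As $\ell$ grows, $u/h$ decreases to $0$. Since $h>(2N+2)ag$, each step is at most
$u\mu/h^2<\mu/g<2/L$. We fix a value of $\ell$ for which (Q3) holds.
\qed

\medskip

We also need to know how $\omega$ moves with the parameters. They occur in $Q$ only through
$A,V_0,\ldots,V_k$, so differentiating $Q(\omega)=0$ gives
\begin{equation}\label{move}
\frac{\partial\omega}{\partial v_{i,p,q}}=\omega^pt^q\gamma_i,
\quad\mbox{where}\quad \gamma_i=\frac{\partial\omega}{\partial v_{i,0,0}} .
\end{equation}
The derivative of the series $E_{i+1}(\omega)$ with respect to $v_{i,0,0}$ equals
$(E_{i+1})_y(\omega)\gamma_i-tE_i(\omega)$. By (\ref{orders}), its order exceeds that of $tE_i(\omega)$.
As $(E_{i+1})_y(\omega)$ is a unit, we conclude that
\begin{equation}\label{gam}
\ord\gamma_i=1+\ord E_i(\omega)\le7\cdot4^ig, \quad\mbox{for $0\le i\le k$}.
\end{equation}

\section{A zero estimate}

We return to an arbitrary $n\ge1$. Let $\br=(r_1,\ldots,r_L)$ be further indeterminates, and put
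$\Omega=\Q(\bv,\br)$ and
$$
r(t)=r_1t+\cdots+r_Lt^L,\qquad \Phi(x,t)=Q(x-r(t),t),\qquad \alpha(t)=r(t)+\omega(t).
$$
By (Q1), the polynomial $\Phi$ is irreducible in $\Omega[x,t]$ and has bidegree $(n,h)$,
that is, degree $n$ in $x$ and $h$ in $t$. It vanishes at $x=\alpha(t)$.

\begin{lemma}\label{zero}
There is a positive integer $c_1$, depending only on $\tau$, such that
$$
\ord G(\alpha)\le c_1(m+1)(d+1)
$$
for every $G$ in $\Omega[x,t]$ of bidegree at most $(m,d)$ which is not divisible by $\Phi$.
\end{lemma}

\pf
The factors of $G$ which do not involve $x$ contribute at most $d$ to the order.
It is therefore enough to consider an irreducible $G$ of exact bidegree $(m,d)$, with $m\ge1$,
and to show that $\nu=\ord G(\alpha)$ is at most $m(d+1)$ times a constant depending only on $\tau$.
If $S$ has bidegree at most $(m',d')$ and is not divisible by $G$, then the resultant of $G$ and $S$
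with respect to $x$ is a nonzero polynomial in $t$ which lies in the ideal $(G,S)$. Hence
\begin{equation}\label{liou}
\min\{\nu,\ord S(\alpha)\}\le md'+m'd .
\end{equation}

Let $z$ stand for one of the variables $x,t$, and let $p$ be an integer. We assume that
$$
z=t\ \mbox{ and }\ p>2d,\qquad\mbox{or}\qquad z=x,\ \ d\ge1\ \mbox{ and }\ p>2m .
$$
Suppose that there are derivations $\partial_0,\ldots,\partial_p$ of $\Omega$, acting on coefficients,
and a nonzero power series $\gamma$, such that $\partial_i\alpha=z(\alpha)^i\gamma$ for $0\le i\le p$.
Here $z(\alpha)$ means $\alpha$ or $t$. We claim that
\begin{equation}\label{claim}
\nu\le\ord\gamma+2md+m+d .
\end{equation}

Assume the contrary, and put $S_i=\partial_iG$. These polynomials have bidegree at most $(m,d)$.
Applying $\partial_i$ to $G(\alpha)$, we get
\begin{equation}\label{diff}
\ord\bigl(S_i(\alpha)+G_x(\alpha)z(\alpha)^i\gamma\bigr)\ge\nu .
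\end{equation}
Thus $S_{i+1}-zS_i$ has order at least $\nu$ at $\alpha$, and (\ref{liou}) shows that it is divisible by $G$.
It follows that $S_p\equiv z^pS_0$ modulo $G$.
If $G$ does not divide $S_0$, then $z^p=S_p/S_0$ as functions on the curve $G=0$.
By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, the function $S_p/S_0$ has degree at most $2md$.
But $t$ has degree $m$ and $x$ has degree $d$ on this curve, so $z^p$ has degree greater than $2md$.
Hence $G$ divides $S_0$, and (\ref{diff}) yields $\ord G_x(\alpha)\ge\nu-\ord\gamma>2md$.
This contradicts (\ref{liou}) with $S=G_x$, and the claim is proved.

It remains to choose derivations suited to the size of $G$.
If $2d<L-1$, we apply (\ref{claim}) with $\partial_i=\partial/\partial r_{i+1}$, $z=\gamma=t$ and $p=L-1$.
So we may assume that $d\ge1$ and $L\le3d$. If $n<n_0$, then (\ref{liou}) with $S=\Phi$ gives
$\nu\le mh+nd\le4n_0md$.

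Let $n\ge n_0$ and $0\le i\le k$. By (\ref{move}), we have derivations as above with $\gamma=\gamma_i$,
$z=t$ and $p=2^ig-1$. We also have such derivations with $\gamma=\gamma_i$, $z=x$ and $p=2^i$.
Indeed, for $l\le2^i$, the series $\alpha^l=(\omega+r)^l$ is an $\Omega$-linear combination of the
$\omega^{l'}t^q$ with $l'\le2^i$ and $q\le2^iL<2^ig$.
Thus (\ref{claim}) holds with $\gamma=\gamma_i$ as soon as
\begin{equation}\label{level}
2^i>2m\quad\mbox{or}\quad 2^ig>2d+1 .
\end{equation}
Suppose that (\ref{level}) holds for some $i\le k$, and take the least one. If $i=0$, then (\ref{gam}) gives
$\ord\gamma_0\le7N_0L\le21N_0d$. If $i\ge1$, then $4^{i-1}g\le6md$ and $\ord\gamma_i\le168md$.
In both cases we are done.

Otherwise, we have $a\le2m$ and $ag\le3d$, so that $\ord\gamma_k\le42md$. If $\ell-ag-1>2d$,
we apply (\ref{claim}) with $\gamma=\gamma_k$, $z=t$ and $p=\ell-ag-1$.
In the remaining case, $\ell\le6d$. Then $h\le(12N_0+16)d$ and $n\le8N_0m$, and
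(\ref{liou}) with $S=\Phi$ gives $\nu\le(20N_0+16)md$.
\qed

\section{Specialization: Proof of Theorem \ref{tm3}}

We put $K=100c_1$ and $c=\max\{7K,n_0\}$. Given the data of Theorem \ref{tm3}, we fix an integer
$L>\max\{2,Mm_0,4/\varepsilon\}$ and take $Q$, $\Phi$ and $\alpha(t)$ as above.
We call a pair of integers $(m,d)$ {\it small} if
$$
1\le m\le m_0\le d\le Mh+1\qquad\mbox{and}\qquad Km\le n\ \mbox{ or }\ Kd\le h .
$$
For a small pair, no nonzero polynomial of bidegree at most $(20m,20d)$ is divisible by $\Phi$.
By Lemma \ref{zero}, the linear map
\begin{equation}\label{inj}
G\longmapsto G(\alpha)\bmod t^{5Kmd}
\end{equation}
is injective on these polynomials. Its matrix has entries in $\Q[\bv,\br]$, and we select a nonzero maximal minor.
Let $\Delta(\bv,\br)$ be the product of these minors, of $r_L$, of the coefficient of $y^nt^J$ in $Q$,
and of the coefficient of $t^u$ in $Q_y(\omega)$.

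By Hilbert's irreducibility theorem, we can give $\bv$ integer values such that
$Q$ is irreducible in $\Q[y,t]$ and $\Delta$ remains a nonzero polynomial in $\br$.
We fix these values. Now $\omega(t)$ is an algebraic power series with rational coefficients,
so it converges near $0$. Below, $X$ is a large number, and the implied constants may depend on
everything fixed so far, but not on $X$, $T$, $\br$ or $R$.

\medskip
\noindent{\it Auxiliary polynomials.}
Let $\br$ be an integer vector with $0\le r_l<2X$ and $\Delta(\br)\ne0$, and let $(m,d)$ be small.
We claim that there are coprime polynomials $G_1,G_2$ in $\Z[x,t]$ such that
\begin{equation}\label{aux}
\deg_xG_i<Km,\quad\deg_tG_i<Kd,\quad H(G_i)\ll X^{Km},\quad\ord G_i(\alpha)\ge5Kmd .
\end{equation}

The polynomials with these degree bounds form a space of dimension $K^2md$.
Vanishing at $\alpha(t)$ to order $q=10Kmd$ imposes $q$ linear conditions, whose coefficients are
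rational numbers $\ll X^{Km}$ with bounded denominators. The lattice of integer solutions has rank at least
$K^2md-q$ and determinant $\ll X^{Kmq}$. Its successive minima are at least $1$. By Minkowski's
second theorem, there are therefore $K^2md-2q$ linearly independent solutions of height $\ll X^{Km}$.

Let $G$ be their primitive greatest common divisor, of bidegree $(m',d')$. Counting dimensions, we get
$$
(Km-m')(Kd-d')\ge K^2md-20Kmd,
$$
so $m'\le20m$ and $d'\le20d$. Since $\Delta(\br)\ne0$, the map (\ref{inj}) is still injective, and $\ord G(\alpha)<5Kmd$.
By Gelfond's inequality for the height of a factor, the quotients of our solutions by $G$ satisfy (\ref{aux}).
They have no common non-constant factor. Hence the first of them is coprime, in $\Q[x,t]$, to some linear combination
of the others with bounded integer coefficients. This proves the claim.

We fix one such pair for each $\br$ and each small $(m,d)$. By B\'ezout's theorem, $G_1$ and $G_2$ have $O(1)$
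common zeros. So, for each $\br$, there are only $O(1)$ integers $T$ for which one of the pairs
$G_1(x,1/T)$, $G_2(x,1/T)$ has a common root. We call these $T$ exceptional for $\br$.

\medskip
\noindent{\it Choice of $T$ and $\br$.}
By the quantitative form of Hilbert's theorem \cite[Chapters 9 and 13]{Se}, the polynomial $Q(y,1/T)$
is irreducible of degree $n$ over $\Q$ for all but $O(X^{1/2}\log X)$ positive integers $T\le2X$.
Thus it is so for $\gg X/\log X$ primes $T$ in $[X,2X]$. For each of them, the intervals
$$
[\,r(1/T),\ r(1/T)+T^{-L}),\qquad 0\le r_1,\ldots,r_L<T,
$$
form a partition of $[0,1)$. There are $\gg X^L$ of them which meet $\cG$, and only $O(X^{L-1})$
have $\Delta(\br)=0$. This leaves $\gg X^{L+1}/\log X$ pairs $(T,\br)$, of which only $O(X^L)$
have $T$ exceptional for $\br$. For large $X$ we can therefore choose a non-exceptional pair.
From now on, $\alpha$ denotes the real number
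$$
\alpha=r(1/T)+\omega(1/T),
$$
and $Y=T^{m_0}$. By (Q2), we have $|\alpha-\theta|\ll T^{-L}$ for some $\theta$ in $\cG$. This gives (c).

\medskip
\noindent{\it The minimal polynomial.}
The integer polynomial $P_T(x)=T^h\Phi(x,1/T)$ is irreducible of degree $n$ over $\Q$ and vanishes at $\alpha$.
Since $Q(y,0)\ne0$ and $0\le r(1/T)<1$, we have $H(P_T)\asymp T^h$.
Its content is bounded. Indeed, the coefficients of $Q$ as a polynomial in $y$ generate an ideal of $\Z[t]$ containing a fixed nonzero integer,
and translation by $r(1/T)$ preserves the content over $\Z[1/T]$. As for the prime $T$, the integer
$P_T(0)$ is congruent modulo $T$ to $(-r_L)^n$ times the coefficient of $y^nt^J$ in $Q$,
so it is not divisible by $T$ when $X$ is large. Consequently,
\begin{equation}\label{size}
H\asymp T^h\quad\mbox{and}\quad|P'(\alpha)|\asymp T^{h-u}.
\end{equation}
Since $h>L$, we have $H\ge Y^M$, and (a) follows from (Q3).

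\medskip
\noindent{\it The approximation measure.}
Let $R$ be as in (b), and let $d$ be the least integer with $H(R)\le T^d$.
Then $m\le m_0\le d\le Mh+1$ and $T^d\le H(R)^2$.
If $S$ is an integer polynomial of degree at most $m'$ which is not divisible by $R$, then
the resultant of $R$ and $S$ is a nonzero integer. The usual column operation on Sylvester's determinant gives
\begin{equation}\label{res}
1\ll|R(\alpha)|\,H(R)^{m'-1}H(S)^m+|S(\alpha)|\,H(R)^{m'}H(S)^{m-1}.
\end{equation}

If $(m,d)$ is not small, then $n<Km$ and $h<Kd$. Taking $S=P$, we get $|R(\alpha)|\gg T^{-2Kmd}$.

If $(m,d)$ is small, then one of the two polynomials $S(x)=T^{Kd}G_i(x,1/T)$ is not divisible by $R$.
By (\ref{aux}), it satisfies $H(S)\ll T^{2Kd}$. The function $G_i(r(t)+\omega(t),t)$ is holomorphic and
$\ll X^{2Km}$ on a fixed disc around $0$, and vanishes at $0$ to order at least $5Kmd$. Schwarz's lemma yields
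$$
|S(\alpha)|\ll T^{Kd+2Km-5Kmd}.
$$
With $m'=Km$, the second term in (\ref{res}) is then $\ll T^{2Km-Kd-2Kmd}\le T^{-K}$.
So the first term is $\gg1$, and $|R(\alpha)|\gg T^{-3Kmd}$.

In both cases, $|R(\alpha)|\ge H(R)^{-7Km}$ if $X$ is large enough. This gives (b) and proves Theorem \ref{tm3}.
\qed

\medskip

For $n\ge n_0$, the smallness of $P'(\alpha)$ is due to a single conjugate. At $t=0$, both $B$ and $W$ have a simple zero at $y=0$.
Hence $u_1$ has a simple zero, while $u_2$ and $u_3$ are $O(|y|^{N/2})$, and $Q(y,0)$ has a zero of order exactly two.
Exactly two roots of $Q(y,1/T)$ thus tend to $0$, and by (\ref{size}) their distance is $\asymp H^{-u/h}$.
Taking $\delta=\tau n$ and $L$ large, we obtain the bound $e_{\rm irr}(n)\ge\tau n$ mentioned in the Introduction.

\section{Prescribed exponents: Proofs of Theorems \ref{tm1} and \ref{tm2}}

Let $c$ be as in Theorem \ref{tm3}, and put $C=3c+3$. Let $R$ be an irreducible integer polynomial of degree $m$.
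Its discriminant is a nonzero integer, so $|R'(\beta)|\gg_mH(R)^{1-m}$ at each root $\beta$.
The distance from $x$ to the nearest root is therefore $\ll_mH(R)^{m-1}|R(x)|$.
There are $\ll_mH^m$ polynomials of degree $m$ and height $H$. Summing over $H$, we find that, for $\kappa>0$ and $Z\ge1$,
the real numbers $x$ such that $|R(x)|<\kappa H(R)^{-Cm}$ for some such $R$ with $H(R)\ge Z$ form a set of measure
\begin{equation}\label{meas}
\ll_m\kappa\,Z^{-(C-2)m}.
\end{equation}

Let $(n_j)_{j\ge1}$ be a sequence of positive integers which takes every value infinitely often.
We construct inductively nested compact intervals $I_0,I_1,\ldots$, irreducible integer polynomials $P_1,P_2,\ldots$, and
numbers $\kappa_1,\kappa_2,\ldots$ in $(0,1]$. We require that, for every $j\ge0$, the following set $\cG_j$ have positive measure:
it consists of the $x$ in $I_j$ such that
\begin{equation}\label{good}
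|R(x)|\ge\Bigl(1+\frac1{j+1}\Bigr)\kappa_mH(R)^{-Cm}
\end{equation}
for every irreducible $R$ of degree $m\le j+1$ other than $\pm P_1,\ldots,\pm P_j$.
By (\ref{meas}), we can start with $I_0=[1/3,2/3]$ and a small $\kappa_1$.

Let $j\ge1$, and assume that $I_{j-1}$ and $\kappa_1,\ldots,\kappa_j$ have been chosen. We apply Theorem \ref{tm3} with
$$
n=n_j,\quad m_0=j,\quad\delta=w_n-w_n^*,\quad\varepsilon=1/j,\quad M\ge\max\{w_n^*+1,\,Cj+2\},
$$
and with a compact set $\cG\subset\cG_{j-1}$ of positive measure lying in the interior of $I_{j-1}$.
It provides $\theta$ and a number $\alpha_j$ with minimal polynomial $P_j$ and height $H_j$, where $Y$ is
as large as we wish. In particular, we may assume that $H_j\ge j$. Set
$$
\rho_j=H_j^{-w_n^*-1}\quad\mbox{and}\quad I_j=[\alpha_j+\rho_j,\ \alpha_j+2\rho_j].
$$
Every $x$ in $I_j$ satisfies $|x-\theta|\le3Y^{-M}$, so $I_j\subset I_{j-1}$ for large $Y$.
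Let $R$ be irreducible of degree $m\le j$ and different from $\pm P_1,\ldots,\pm P_j$. We distinguish three ranges for its height.

If $H(R)<Y$, then, for $x$ in $I_j$,
$$
|R(x)-R(\theta)|\ll_jY^{1-M}\le Y^{-1}H(R)^{-Cm}.
$$
Since $\theta$ satisfies (\ref{good}) with the larger factor $1+1/j$, the inequality (\ref{good}) holds on all of $I_j$ for large $Y$.

If $Y\le H(R)\le\rho_j^{-1/(3cm)}$, then (b) applies. For $x$ in $I_j$ and large $Y$, it gives
$$
|R(x)|\ge H(R)^{-cm}-O_j\bigl(\rho_jH(R)\bigr)\ge\tfrac12H(R)^{-cm},
$$
and again (\ref{good}) holds on all of $I_j$.

Finally, by (\ref{meas}), the polynomials with $H(R)>\rho_j^{-1/(3cm)}$ violate (\ref{good}) only on a set of total measure
$\ll_j\rho_j^{1+1/(3c)}$. This is less than $\rho_j/3$ for large $Y$.

We now fix $Y$. Then we choose $\kappa_{j+1}$ so small that the polynomials of degree $j+1$ violate (\ref{good})
on a set of measure less than $\rho_j/3$. Thus $\cG_j$ has positive measure, and the induction is complete.

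Let $\xi$ be the common point of the intervals $I_j$. It is a limit of points of the sets $\cG_j$, so
\begin{equation}\label{other}
|R(\xi)|\ge\kappa_mH(R)^{-Cm}
\end{equation}
for every irreducible $R$ of degree $m$ which is not one of the $\pm P_j$.
Consider now $P_j$, with $n=n_j$ and $\delta=w_n-w_n^*$. By (a), we have $|P_j'(\alpha_j)|\ge H_j^{-\delta}$,
whereas $H_j\rho_j=H_j^{-w_n^*}$ and $w_n^*\ge\delta+1$. If $Y$ has been taken large enough at each step, Taylor's formula at $\alpha_j$ shows that
$$
\tfrac12\rho_j|P_j'(\alpha_j)|\le|P_j(\xi)|\le3\rho_j|P_j'(\alpha_j)|,
$$
and that $P_j$ has no other root within $3\rho_j$ of $\alpha_j$. Hence, as $j$ tends to infinity with $n_j=n$,
\begin{equation}\label{chosen}
|P_j(\xi)|=H_j^{-w_n+o(1)}\quad\mbox{and}\quad\min_{P_j(\beta)=0}|\xi-\beta|\asymp H_j^{-w_n^*-1}.
\end{equation}

No irreducible polynomial vanishes at $\xi$, so $\xi$ is transcendental, and (\ref{chosen}) gives
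$w_n(\xi)\ge w_n$ and $w_n^*(\xi)\ge w_n^*$. For the reverse inequalities, recall that both sequences are non-decreasing
and that $Cm\le w_m^*\le w_m$. By (\ref{other}) and (\ref{chosen}), for every $\eta>0$ we have
$$
|R(\xi)|\gg_{\xi,n,\eta}H(R)^{-w_n-\eta}
$$
for all irreducible $R$ of degree at most $n$. Gelfond's inequality \cite[Lemma A.3]{BuLiv} extends this to all nonzero
integer polynomials of degree at most $n$. Thus $w_n(\xi)=w_n$.
If $\beta$ is algebraic of degree $m\le n$, with $|\xi-\beta|\le1$, and its minimal polynomial $R$ is not one of the $\pm P_j$, then (\ref{other}) gives
$$
|\xi-\beta|\gg_n\frac{|R(\xi)|}{H(R)}\ge\kappa_mH(\beta)^{-Cm-1}.
$$
Together with (\ref{chosen}), this shows that $w_n^*(\xi)=w_n^*$, and Theorem \ref{tm1} is proved.
\qed

\medskip

To deduce Theorem \ref{tm2}, choose $\tau$ with $\delta<\tau<3/4$, and let $\sigma\ge C(\tau)$.
Apply Theorem \ref{tm1} with $w_n^*=\sigma n$ for all $n$, with $w_n=\sigma n$ for $n<C$, and with
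$w_n=(\sigma+\delta)n$ for $n\ge C$.
\qed

\end{document}
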